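\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\fh}{\mathfrak h}
\newcommand{\cX}{\mathcal X}
\newcommand{\cR}{\mathcal R}
\newcommand{\CZ}{\operatorname{CZ}}
\title{Contact links, flops and Gopakumar--Vafa invariants\\
of compound Du Val singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Introduction}

We show in this paper that the curve counting invariants of a threefold flop are determined by the contact structure on the link of its singularity. Let $(Y,y)$ be an isolated compound Du Val (cDV) singularity, that is, a Gorenstein terminal threefold point. Its link $L$ is a simply connected $5$-manifold, and the complex tangencies define a contact structure on $L$ which depends only on the germ \cite{Va}. If $X\to Y$ is a small resolution, then a general deformation breaks its exceptional locus into disjoint $(-1,-1)$-curves. The number $n_\beta$ of these in a given class $\beta$ is the genus zero Gopakumar--Vafa invariant \cite{BKL,Ka2}. The smooth manifold $L$ retains almost nothing of this: by Smale's classification it is a connected sum of copies of $S^2\times S^3$, one for each exceptional curve of $X$. The question is whether the contact manifold $L$ determines the $n_\beta$.

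McLean \cite{Mc} proved that the contact link of a canonical singularity determines its minimal discrepancy, but this is the same for all singular cDV points. For the singularities $xy=z^2-t^{2k}$, whose only invariant is $n=k$, Uebele \cite{Ue} showed that the links are pairwise distinct. Evans and Lekili \cite{EL}, and then Adaloglou, Pasquotto and Zanardini \cite{APZ}, distinguished the links in further families. These results come from calculations of symplectic (co)homology for particular weighted homogeneous equations. As far as we know, the question has been open in general, even in type $\mathrm{cA}_n$.

Our main result, Theorem~\ref{main}, answers it for all isolated cDV points. We do not assume that a small resolution exists, and work with $\Q$-factorializations instead. The theorem says that \emph{a contactomorphism between the links of two isolated cDV singularities induces a bijection between their $\Q$-factorializations, which preserves the ample cones and all the invariants $n_\beta$}.

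In \S\ref{s1}, we place a small deformation of $X$ inside a projective threefold $M$ fibred by rational surfaces. In \S\ref{s2}, we use the contactomorphism to cut out this piece and insert the corresponding piece for the second singularity. This gives a closed symplectic manifold $M'$. Stretching the neck shows that the spheres of Chern number one sweep out the same classes in $M$ and in $M'$ (Proposition~\ref{neck}). In \S\ref{s3}, we prove that these classes determine the $n_\beta$, through the associativity of the quantum product. Neck stretching was first used to compare Gromov--Witten invariants across a flop by Li and Ruan \cite{LR}, and was applied to links of singularities in \cite{Mc}. Reconstruction from associativity is due to Kontsevich and Manin \cite{KoM}; it was applied to flops in \cite{LLW}, where the exceptional invariants are the input rather than the output.

In \S\ref{s4}, we give some applications. The link determines the length of an irreducible flop and the dimension of its contraction algebra. We also classify up to contactomorphism the links of all $\mathrm{cA}_n$ points which have a small resolution (Corollary~\ref{cA}).

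\section{Small modifications and Gopakumar--Vafa invariants}\label{s1}

Homology and cohomology have rational coefficients unless otherwise stated, and contactomorphisms preserve the coorientation. Singularities are analytic germs.

Let $(Y,y)$ be an isolated cDV point. Its class group is $H^2(L,\Z)$ by \cite{Fl}. A \emph{$\Q$-factorialization} is a small projective modification $X\to Y$, with $X$ normal, on which every Weil divisor of $Y$ becomes $\Q$-Cartier. Thus $H^2(X)\cong H^2(L)$, and the exceptional curves $C_1,\dots,C_\ell$ form a basis of $H_2(X)\cong H_2(L)$. There are finitely many $\Q$-factorializations, and their nef cones are the maximal cones of a fan covering $H^2(L,\R)$ \cite{Kaw}.

We recall the standard description of $X$ \cite{Re,Pi,KM,Sl}. A general hyperplane section $t=0$ of $Y$ is a Du Val point, of type $\mathrm A_r$, $\mathrm D_r$ or $\mathrm E_r$. Its versal deformation is a polynomial family of surfaces in $\C^3$ over $\fh/W$, where $\fh$ is the Cartan algebra and $W$ the Weyl group. The surface $t=0$ in $X$ is obtained from the minimal resolution by contracting the curves in a set $I$ of simple roots. The remaining simple roots correspond to the $C_i$. Let $W_I$ be the group generated by the reflections in $I$. The pullback of the versal family to $\fh/W_I\cong\C^r$ has a projective partial simultaneous resolution
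\[
\cX_I\longrightarrow \fh/W_I ,
\]
and $X$ is induced from this by a holomorphic germ $\psi\colon(\C,0)\to(\fh/W_I,0)$. Each rational class in $H^2(X)$ comes from an algebraic $\Q$-line bundle on $\cX_I$, which is relatively ample if the class is ample. Since $y$ is isolated, the image of $\psi$ is not contained in the image of any root hyperplane.

Write $Y\subset\C^4$ accordingly, with coordinates $x,y,z,t$, and let $\lambda$ be the standard Liouville form on $\C^4$. The negative Liouville flow identifies a punctured neighbourhood of the singular point with the negative half of the symplectization of $L$. Hence any contact form $\alpha$ for the contact structure, once multiplied by a small constant, is the restriction of $\lambda$ to a hypersurface surrounding the singular point. This hypersurface has a collar $\bigl((-1,1)\times L,\ e^s\alpha\bigr)$. We fix $\alpha$ so scaled.

Now replace $\psi$ by a polynomial map $\psi^*\colon\C\to\fh/W_I$, obtained by truncating its Taylor series at a high order and adding a small general constant. Pulling back the two families by $\psi^*$ gives an affine hypersurface $Y^*\subset\C^4$ and a projective morphism $\pi\colon U\to Y^*$. If $\psi^*$ is close enough to $\psi$, Gray stability shows that $Y^*$ still contains a hypersurface $(L,\alpha)$ with such a collar. We denote by $V\subset U$ the inverse image of the compact region which it bounds.

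\begin{prop}\label{loc}
With this notation:
\begin{enumerate}
\item[(a)] $U$ is smooth, $Y^*$ has only nodes, and $\pi$ is a small resolution. The function $t$ is a submersion along each exceptional curve.
\item[(b)] Restriction gives $H^2(V)\cong H^2(L)$. Every class in $H^2(L)$ comes from a $\Q$-line bundle on $U$, which may be taken $\pi$-ample if the class is ample on $X$.
\item[(c)] For $\beta\in H_2(L)$, let $n_\beta(X)$ be the number of exceptional curves in $V$ of class $\beta$. The classes with $n_\beta(X)\neq0$ include the $C_i$, and are nonnegative integral combinations of them.
\end{enumerate}
\end{prop}

\begin{proof}
The curve $\psi^*$ meets the images of the root hyperplanes transversely at general points. For a root in the span of $I$, the map $\fh/W_I\to\fh/W$ is \'etale at such a point, and $U=Y^*$ has local equation $xy=z^2-t$. For any other root, $Y^*$ has local equation $xy=z^2-t^2$, and $U$ is the simultaneous resolution. This proves (a).

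The manifold $V$ is a smoothing of $X$. The singularities of $X$ are isolated hypersurface points, whose Milnor fibres are $2$-connected. Hence $H^2(V)\cong H^2(X)\cong H^2(L)$. The line bundles in (b) are pulled back from $\cX_I$.

The curve arising from a positive root has as its class the image of that root modulo $I$. For a simple root not in $I$, the image of the corresponding hyperplane passes through $\psi(0)$. It therefore has positive local intersection number with $\psi$, and so meets $\psi^*$ nearby. This proves (c).
\end{proof}

The $n_\beta(X)$ are sums of local intersection numbers of $\psi$ with components of the discriminant, and so do not depend on $\psi^*$. They are the Gopakumar--Vafa invariants of $X$; see \cite{BKL,Ka2} for smooth $X$, and \cite{NW} in general. By (c), they determine the ample cone of $X$.

We next compactify the generic fibre of $t\colon Y^*\to\C$ to a smooth projective surface, in such a way that every boundary curve is defined over $\C(t)$. We write $S$ for the resulting compactification of a general complex fibre, and $R\subset H_2(S,\Z)$ for the orthogonal complement of its boundary curves. Every $2$-cycle in the affine part of $S$ has its class in $R$. There are three cases.

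\smallskip
\noindent\emph{Type $\mathrm A_r$.} The fibre is $xy=P(z)$, with $P$ monic of degree $r+1$. We complete it to a conic bundle over the $z$-line, with smooth fibre over $z=\infty$. The boundary consists of that fibre and two sections. If $e_1,\dots,e_{r+1}$ are the components $x=0$ of the singular conics, then $R=\{\sum m_ie_i:\sum m_i=0\}$.

\smallskip
\noindent\emph{Type $\mathrm D_r$.} The fibre is $x^2+zy^2+2cy+P(z)=0$, with $P$ monic of degree $r-1$. Again we complete it to a conic bundle. As $P$ is monic, the conic has a point over $\C(t)((1/z))$, and so we may take the fibre over $z=\infty$ to be smooth. The boundary consists of that fibre, of class $f$, and an irreducible bisection. There are $r$ singular conics, with components $e_i$ and $f-e_i$, and $R=\{\sum m_ie_i+kf:\sum m_i+2k=0\}$.

\smallskip
\noindent\emph{Type $\mathrm E_r$.} For $r=6,7,8$, we use the equations
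\[
x^2+xz^2+y^3,\qquad x^2+y^3+yz^3,\qquad x^2+y^3+z^5 .
\]
We give $(x,y,z)$ the weights $(1,1,1)$, $(2,1,1)$, $(3,2,1)$, and homogenize in degrees $3$, $4$, $6$ respectively. The versal deformation may be written with monomials of smaller degree. The closure of the fibre is then a del Pezzo surface of degree $9-r$, and its boundary is a fixed cuspidal anticanonical curve. We obtain $S$ by blowing up $9-r$ fixed smooth points of this curve. Thus $K_S^2=0$, and $R$ is the negative definite lattice $\mathrm E_r$.

\begin{lem}\label{comp}
There is a smooth projective threefold $M\supset U$ such that $t$ extends to a morphism $M\to\PP^1$ with general fibre $S$. It carries a closed semipositive $(1,1)$-form $\Omega$ which is K\"ahler away from the exceptional curves of $\pi$, and which equals $\pi^*d\lambda$ near $V$, its collar and all these curves.
\end{lem}

\begin{proof}
The boundary of the generic fibre has affine complement, and so is the support of an effective ample divisor \cite{Go}. A large multiple of this divisor embeds the generic fibre by functions $1,x,y,z,g_1,\dots,g_k$. Multiplying by polynomials in $t$, we may assume that the $g_j$ are regular on $Y^*$. Take the closure of $Y^*$ in $\PP^1\times\PP^{k+3}$, and resolve its singularities at infinity by blowing up. This gives a projective threefold $M_0$ with general fibre $S$, whose boundary is the support of an effective ample divisor. We let $M$ be the small resolution of $M_0$ given by $U$.

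A Fubini--Study form for the ample divisor has an exhausting strictly plurisubharmonic potential $\phi$ on $Y^*$. Let $\rho$ be the standard quadratic potential for $d\lambda$. Given a compact set $K\subset Y^*$, choose $a>\max_K\phi$, and then $\delta>0$ with $\delta\rho<1$ on $\{\phi\le a+2\}$. On this last set, replace $\phi$ by a regularized maximum of $\phi$ and $a+\delta\rho$. The resulting K\"ahler form on $M_0$ equals $\delta\,d\lambda$ near $K$. We take $K$ large, divide by $\delta$ and pull back to $M$.
\end{proof}

Let $i\colon S\to M$ denote the inclusion. Line bundles on $U$ extend to $M$, so Proposition~\ref{loc}(b) shows that $H_2(L)$ injects into $H_2(M)$. By (c), its image is spanned by exceptional curves, and by (a) each of these can be moved into a nearby affine fibre. Therefore
\begin{equation}\label{inR}
H_2(L)\subset i_*(R\otimes\Q)\subset H_2(M).
\end{equation}

\section{Exchange of fillings and Gromov--Witten invariants}\label{s2}

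Suppose now that $(Y',y')$ is a second isolated cDV point, whose link is identified with $L$ by a contactomorphism. Choose a general rational class $A\in H^2(L)$ in the ample cone of $X$. It is ample on some $\Q$-factorialization $X'$ of $Y'$.

We must first make a good choice of $\alpha$. A cDV link is simply connected and its contact structure has $c_1=0$, so Conley--Zehnder indices are canonically defined. The \emph{lower index} of a closed Reeb orbit in dimension five is its Conley--Zehnder index minus half its nullity. McLean's theorem (\cite{Mc}, Theorem~1.1) says here that the supremum, over all contact forms, of the least lower index of a closed orbit is twice the minimal discrepancy. Our singularities are terminal, so there is a form for which all lower indices are positive. The lower index is lower semicontinuous, and so this form has the following property.
\begin{quote}
$(*)$\quad For each $P>0$, there are arbitrarily close nondegenerate contact forms whose closed orbits of period at most $P$ all have $\CZ\ge1$.
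\end{quote}

We take $\alpha$ to be such a form, scaled so as to occur in both $Y$ and $Y'$. The construction of \S\ref{s1} gives $V\subset M$ for $X$, and a piece $V'$ for $X'$ with the same collar. Put
\[
Z=M\setminus\operatorname{int}V,\qquad M'=Z\cup_L V' .
\]
The form $\Omega$ on $Z$ and the pullback of $d\lambda$ to $V'$ fit together to give a closed form $\Omega'$ on $M'$. By Proposition~\ref{loc}(b) and Mayer--Vietoris,
\[
H_2(M)=H_2(Z)=H_2(M'),\qquad H^2(M)=H^2(Z)=H^2(M').
\]
These identifications preserve $c_1$, and $c_1$ vanishes on $L$.

The forms $\Omega$ and $\Omega'$ degenerate along the exceptional curves. To correct this, extend $A$ to a relatively ample class on $M$, and also to one on $V'$. Represent these by curvature forms which are positive near the exceptional curves. On the collar, the two forms differ by an exact form. We thus obtain closed forms $\eta$ on $M$ and $\eta'$ on $M'$ which agree on $Z$. For all small $\varepsilon>0$, the forms $\Omega+\varepsilon\eta$ and $\Omega'+\varepsilon\eta'$ are symplectic.

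We consider the genus zero Gromov--Witten invariants of these two symplectic manifolds \cite{LT}, summed over the integral classes with a given rational class. They do not depend on $\varepsilon$, and for $M$ they agree with the algebraic invariants. If $\beta\ne0$ and $c_1\cdot\beta=0$, the invariant is a number $N_\beta$. If $c_1\cdot\beta=1$, we define $G_\beta\in H^2$ by letting $G_\beta\cdot\gamma$ be the count of spheres of class $\beta$ which meet a $2$-cycle $\gamma$. Thus $G_\beta$ is the class of the ruled surface swept out by these spheres. We extend $n_\beta(X)$ and $n_\beta(X')$ by zero to classes outside $H_2(L)$.

\begin{prop}\label{neck}
If $c_1\cdot\beta=1$, then $G_\beta(M)=G_\beta(M')$. If $c_1\cdot\beta=0$, then
\[
N_\beta(M)-N_\beta(M')=\sum_{k>0}\frac{n_{\beta/k}(X)-n_{\beta/k}(X')}{k^3}.
\]
\end{prop}

\begin{proof}
There may be exceptional curves of $\pi$ outside $V$. They lie over nodes, so we can enclose them in small disjoint regions whose boundaries are also contact hypersurfaces satisfying $(*)$. Let $B$ be the union of $V$ with these regions, and let $Z_0$ be the complement in $M$ of $B$ and an outer collar of $\partial B$. The map $H_2(Z_0)\to H_2(M)$ is onto. On $B$ and its collar, $\Omega$ is exact and the canonical bundle is trivial. In particular, $c_1$ is represented by a closed form $\kappa$ supported in the interior of $Z_0$.

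Fix $\beta$. By Stokes' theorem, the periods of the Reeb orbits arising below are bounded in terms of $\Omega\cdot\beta$. Using $(*)$, we move $\partial B$ slightly within its collar, so that its contact form is nondegenerate and all orbits up to this bound have $\CZ\ge1$.

Choose an almost complex structure $J$ which is the given complex structure near the exceptional curves, is compatible with $\Omega$ away from them, and is cylindrical on the collars. Let $\widehat Z_0$ be the completion of $Z_0$ by negative cylindrical ends. Every nonconstant finite energy punctured sphere in $\widehat Z_0$ enters the interior of $Z_0$, since it has no positive punctures. It covers a somewhere injective sphere $w$. For generic $J$ on $Z_0$, all such $w$ are regular (see \cite{We}). The index formula in real dimension six then gives
\begin{equation}\label{ind}
0\le\operatorname{ind}(w)=2c_1(w)-\sum_{o}\CZ(o),\qquad c_1(w)=\int w^*\kappa ,
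\end{equation}
where $o$ runs over the asymptotic orbits of $w$. When $c_1\cdot\beta=1$, we choose the cycle $\gamma$ generically in the interior of $Z_0$. It then misses all the $w$ of index at most one, since these sweep out a set of dimension at most three.

Let $J_T$ be obtained from $J$ by stretching the collars to length $T$. For each $T$, it is tamed by $\Omega+\varepsilon\eta$ once $\varepsilon$ is small enough, and so it may be used to calculate the invariants. Consider the stable $J_T$-holomorphic maps of class $\beta$, required to meet $\gamma$ if $c_1\cdot\beta=1$. We claim that, for $T$ large, each of them either misses $B$ or has image in an exceptional curve.

Suppose that there are counterexamples $u_T$ for a sequence $T\to\infty$. A nonconstant component of $u_T$ which is not exceptional has positive $\Omega$-area. By exactness it must meet $Z_0$, and so by monotonicity the number of such components is bounded. Since the image of $u_T$ is connected, one of them also meets $B$.

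We cannot apply the compactness theorem directly to the degenerate form $\Omega$. However, the blowup $\widetilde M$ of $M$ in the exceptional curves is also the blowup of $M_0$ in its nodes. It therefore has a K\"ahler form in the class $\Omega-\delta E$, where $E$ is the exceptional divisor, which agrees with $\Omega$ outside a small neighbourhood of $E$. The structures $J_T$ lift to $\widetilde M$ and are compatible with this form. The proper transforms of the nonexceptional components have area at most $\Omega\cdot\beta$. By \cite{BEHWZ}, a subsequence of them converges to holomorphic buildings.

The nonconstant top level components of these buildings are covers, of degrees $d_j$ say, of somewhere injective spheres $w_j$ in $\widehat Z_0$. At least one $w_j$ has a puncture, and
\[
c_1\cdot\beta=\sum_j d_j\,c_1(w_j).
\]
By (\ref{ind}), each $c_1(w_j)$ is a nonnegative integer, and it is positive if $w_j$ has a puncture. This is impossible when $c_1\cdot\beta=0$. When $c_1\cdot\beta=1$, the punctured sphere has $c_1=1$ and index at most one, and all the others have $c_1=0$ and index zero. None of them meets $\gamma$, which is again impossible. The claim is proved.

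The argument applies equally to $M'$, with the same choices outside $V'$; the blowup only involves a neighbourhood of the exceptional curves. For $T$ large, each of the two moduli spaces is therefore a disjoint union of open and closed parts. The part consisting of maps which miss $B$ is the same for $M$ and $M'$, together with its deformation theory, and so it makes the same contribution to both invariants. If $c_1\cdot\beta=1$, there is no other part.

If $c_1\cdot\beta=0$, the remaining maps are covers of $(-1,-1)$-curves, near which the structure is integrable. As in the calculation of exceptional invariants in \cite{Wi}, each curve of class $\beta/k$ contributes $1/k^3$, by the Aspinwall--Morrison formula \cite{Vo}. The curves outside $V$ and $V'$ are common to both manifolds, and the result follows.
\end{proof}

\section{Recovery of the invariants $n_\beta$ from ruled surfaces}\label{s3}

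Proposition~\ref{neck} does not yet relate $n_\beta(X)$ to $n_\beta(X')$. The relation comes from associativity, which gives linear equations for the invariants of Chern number zero, with the classes $G_\beta$ as coefficients. We shall see that the curves in the fibres of $M\to\PP^1$ supply enough of these equations.

\begin{thm}\label{main}
Let $Y$ and $Y'$ be isolated cDV singularities, and let $\varphi\colon L\to L'$ be a contactomorphism of their links. For each $\Q$-factorialization $X$ of $Y$, there is a unique $\Q$-factorialization $X'$ of $Y'$ whose ample cone corresponds under $\varphi$ to that of $X$. Moreover,
\[
n_{\varphi_*\beta}(X')=n_\beta(X)\qquad\text{for all }\beta\in H_2(L).
\]
\end{thm}

\begin{proof}
We identify the links by $\varphi$, and choose $X'$, $M$ and $M'$ as in \S\ref{s2}. By Proposition~\ref{loc}(c), it is enough to prove the equality of the $n_\beta$.

Take a real class $\omega$, close to the common symplectic class of $M$ and $M'$, which is injective as a map $H_2(M)\to\R$. Let $\Lambda$ be the Novikov field of series $\sum a_\beta q^\beta$ with rational coefficients, having only finitely many terms with $\omega\cdot\beta$ below any given bound. The \emph{leading term} of a series is the one for which $\omega\cdot\beta$ is least. The $3$-point function of $M$ on $H^2(M)$ is
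\[
\Phi(D_1,D_2,D_3)=D_1D_2D_3+\sum_{c_1\cdot\beta=0}N_\beta\,
(D_1\cdot\beta)(D_2\cdot\beta)(D_3\cdot\beta)\,q^\beta .
\]
Define $\Phi'$ similarly for $M'$, and put $\Delta=\Phi-\Phi'$, extended $\Lambda$-linearly. We shall prove that $\Delta=0$. This gives $N_\beta(M)=N_\beta(M')$ for all $\beta$, and the theorem then follows from Proposition~\ref{neck} by induction on $\omega\cdot\beta$.

Let $\cR\subset H^2(M)\otimes\Lambda$ be the radical of $\Delta$, that is, the space of $D$ with $\Delta(D,\cdot,\cdot)=0$. A class which vanishes on $L$ is represented by a form supported in the interior of $Z$, so its cup products are the same on $M$ and $M'$. By Proposition~\ref{neck}, all the exponents occurring in $\Delta$ lie in $H_2(L)$. Hence $\cR$ contains every class which vanishes on $L$. In particular, it contains $c_1$.

The small quantum product $D_1*D_2$ has no component in $H^6$. Its component in $H^4$ is $\Phi(D_1,D_2,\cdot)$, and its component in $H^2$ is $\sum(D_1\cdot\beta)(D_2\cdot\beta)G_\beta q^\beta$. Therefore $\int_M(D_1*D_2)\cup(D_3*D_4)$ equals
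\begin{equation}\label{wdvv}
\sum_{c_1\cdot\beta=1}q^\beta\Bigl((D_3\cdot\beta)(D_4\cdot\beta)\,\Phi(D_1,D_2,G_\beta)
+(D_1\cdot\beta)(D_2\cdot\beta)\,\Phi(D_3,D_4,G_\beta)\Bigr).
\end{equation}
By associativity, this is symmetric in $D_1,\dots,D_4$. The same holds on $M'$, with the same $G_\beta$. So (\ref{wdvv}) remains symmetric when $\Phi$ is replaced by $\Delta$. By (\ref{inR}), it then remains symmetric when the sum is restricted to a single coset of $i_*(R\otimes\Q)$. Fix such a coset, and write
\[
G=\sum G_\beta\,q^\beta,\qquad \partial_DG=\sum(D\cdot\beta)\,G_\beta\,q^\beta
\]
for the sums over it. Putting $D_4=c_1$, we obtain
\[
\Delta(D_1,D_2,\partial_{D_3}G)=\Delta(D_1,D_3,\partial_{D_2}G).
\]
Thus $\partial_DG$ lies in $\cR$ whenever $D$ does. Since $\partial_{c_1}G=G$, we have shown that
\begin{equation}\label{rad}
G\in\cR,\qquad\text{and}\qquad D\in\cR\ \Longrightarrow\ \partial_DG\in\cR .
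\end{equation}

We now transfer these statements to $S$. Let $\sigma\colon H^2(M)\to R\otimes\Q$ be restriction to $S$ followed by orthogonal projection, and let $R_0$ be its image. By (\ref{inR}), the kernel of $\sigma$ is contained in $\cR$. It is therefore enough to show that
\[
\sigma(\cR)=R_0\otimes\Lambda .
\]
Each boundary curve of $S$ is the restriction of a divisor on $M$. This has two consequences. First, every $c\in R_0$ is equal to $D|_S$ for some $D$, and so $c\cdot b$ depends only on $i_*b$, for $b\in H_2(S)$. Secondly, two integral classes on $S$ have images in the same coset of $i_*(R\otimes\Q)$ if and only if they differ by an element of $R$.

Suppose that $c_1\cdot\beta=1$ and that $\beta$ has degree zero over $\PP^1$. Stable maps of class $\beta$ lie in fibres. The normal bundle of $S$ is trivial and the genus is zero, so the virtual class restricts over a general point of $\PP^1$ to the virtual class for $S$. Hence
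\begin{equation}\label{fib}
G_\beta|_S=\sum_{i_*b=\beta}N^S_b\,b ,
\end{equation}
where $N^S_b$ is the genus zero invariant of $S$ in the class $b$, with $K_S\cdot b=-1$. For a generic almost complex structure on $S$, a stable map in such a class is a simple sphere. The adjunction inequality therefore gives $N^S_b=0$ if $b^2<-1$, while $N^S_b=1$ for the class of a $(-1)$-curve (see \cite{MS}). We treat the three types in turn.

\smallskip
\noindent\emph{Type $\mathrm A_r$.} We use the coset of $e_1$. The only classes in $e_1+R$ with $b^2\ge-1$ are $e_1,\dots,e_{r+1}$. On this set, define the $\Lambda$-valued function $v(b)=q^{i_*b}$. Sending $c$ to the function $b\mapsto c\cdot b$ identifies $R\otimes\Lambda$ with the space of functions modulo constants.

By (\ref{fib}), $\sigma(G)$ corresponds to $-v$. If $D|_S\in R_0\otimes\Lambda$ gives the function $h$, then $\sigma(\partial_DG)$ corresponds to $-vh$. It follows from (\ref{rad}), by induction on the degree, that $\sigma(\cR)$ contains every polynomial in $v$. But for $c\in R_0$, the number $c\cdot b$ depends only on $v(b)$. By interpolation, it is a polynomial in $v$ with coefficients in $\Lambda$, as required.

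\smallskip
\noindent\emph{Type $\mathrm D_r$.} We again use the coset of $e_1$. The classes with $b^2\ge-1$ are now the $e_j$ and the $f-e_j$. Put $v(b)=q^{i_*b}$ and $v'(b)=v(f-b)$. Here $R\otimes\Lambda$ is identified with the space of functions which are odd under $b\mapsto f-b$.

By (\ref{fib}), $\sigma(G)$ corresponds to $v'-v$, and $D\mapsto\partial_DG$ corresponds to multiplication by $-(v+v')$. Hence $\sigma(\cR)$ contains $(v-v')F(v+v')$ for every polynomial $F$. For $c\in R_0$, the function $c\cdot b$ is odd and depends only on $v(b)$; in particular, it vanishes where $v=v'$. The sum $v+v'$ determines the unordered pair of monomials $\{v,v'\}$. So by interpolation this function has the required form.

\smallskip
\noindent\emph{Type $\mathrm E_r$.} In this case we use infinitely many cosets. Let $e$ be one of the exceptional curves introduced in the boundary of $S$, and let $f=-K_S$. Both are orthogonal to $R$, and $e^2=-1$, $e\cdot f=1$, $f^2=0$. Write $\langle\ ,\ \rangle$ for minus the intersection form on $R$, and $|\ |$ for the associated norm. For $k>0$ and $\mu\in R$, the class $b=e+kf+\mu$ satisfies
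\[
K_S\cdot b=-1,\qquad b^2=-1+2k-|\mu|^2 .
\]
Thus $N^S_b=0$ if $|\mu|^2>2k$. If $|\mu|^2=2k$, then $N^S_b=1$. Indeed $S$ deforms to the blowup of $\PP^2$ in nine very general points, and there every class with $b^2=K\cdot b=-1$ is represented by a $(-1)$-curve.

Let $\bar\mu$ denote the orthogonal projection of $\mu$ to $R_0$. For fixed $k$, the class $i_*b$ determines $\bar\mu$ and is determined by it. Since $\sigma(G_\beta)$ lies in $R_0$, equation (\ref{fib}) shows that, for the coset of $e+kf$,
\[
\sigma(G)=\sum_{|\bar\mu|^2\le2k}a_{\bar\mu}\,\bar\mu\;q^{i_*b}
\]
with $a_{\bar\mu}\in\Q$. If $\mu_0\in R\cap R_0$ has $|\mu_0|^2=2k$, then $a_{\mu_0}=1$, because every other element of $R$ with projection $\mu_0$ is longer.

We may assume that $R_0\neq0$. Put $w=\sigma(\omega)\in R_0\otimes\R$, so that $\omega\cdot i_*b=\text{const}-\langle w,\bar\mu\rangle$ on the coset. Choose $\mu_0\in R\cap R_0$ making an arbitrarily small angle with $w$. The lattice $R$ is even, so we may take $2k=|\mu_0|^2$. The vector $\bar\mu$ in the leading term of $\sigma(G)$ then satisfies
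\[
|\bar\mu|\le|\mu_0|,\qquad\langle w,\bar\mu\rangle\ge\langle w,\mu_0\rangle .
\]
Its angle with $w$ is therefore no larger than that of $\mu_0$. As $\mu_0$ varies, the real span of these leading vectors must contain $w$. But $w$ lies in no proper rational subspace of $R_0\otimes\R$, since $i_*$ is injective on $R_0$ and $\omega$ is injective on $H_2(M)$. So the leading vectors span $R_0$. Vectors with linearly independent leading coefficients are linearly independent over $\Lambda$, and hence the elements $\sigma(G)$ span $R_0\otimes\Lambda$.

\smallskip
In each case $\sigma(\cR)=R_0\otimes\Lambda$. Thus $\Delta=0$, and the theorem is proved.
\end{proof}

\section{An application to the classification of links}\label{s4}

Several familiar invariants of a terminal point are functions of the $n_\beta$ or of the ample cones, and Theorem~\ref{main} shows that they are contact invariants.

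\begin{cor}
Let $Y$ and $Y'$ be terminal threefold singularities with contactomorphic links.
\begin{enumerate}
\item[(a)] They have the same number of $\Q$-factorializations.
\item[(b)] Suppose that both have small resolutions with irreducible exceptional curve. Then the two curves have the same length, the general hyperplane sections of $Y$ and $Y'$ have the same Dynkin type, and the two contraction algebras have the same dimension.
\end{enumerate}
\end{cor}

\begin{proof}
For cDV points, (a) is part of the theorem. In general, the universal cover $\widetilde L$ of $L$ is the link of the index one cover, which is smooth or cDV. The contactomorphism lifts to the universal covers, and so preserves the fan on $H^2(\widetilde L,\R)$. The small modification of $Y$ associated with a Weil divisor is the quotient of the one associated with its pullback. Hence the fan on $H^2(L,\R)$ is the restriction of the fan on $H^2(\widetilde L,\R)$, and it is also preserved.

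In (b), write $n_k$ for the invariant of $k$ times the exceptional curve. Since $n_1>0$ on both sides, the theorem identifies the classes of the two curves, and so all the $n_k$ agree. The length is the largest $k$ with $n_k\ne0$ \cite{BKL}, and it determines the Dynkin type \cite{KM}. The contraction algebra has dimension $\sum k^2n_k$ \cite{To}.
\end{proof}

An isolated $\mathrm{cA}_n$ point has an equation $xy=g(z,t)$, where $g=0$ is a reduced plane curve germ. It has a small resolution exactly when all the branches of this curve are smooth \cite{Ka1}. For these singularities, we obtain a complete classification.

\begin{cor}\label{cA}
Let $g$ and $g'$ define singular reduced plane curve germs with smooth branches. The links of $xy=g(z,t)$ and $xy=g'(z,t)$ are contactomorphic if and only if there is a bijection between the branches which preserves their pairwise intersection multiplicities, that is, if and only if the two curves are equisingular.
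\end{cor}

\begin{proof}
After changing coordinates, we may write $g=\prod_{j=1}^m(z-g_j(t))$, with $g_j(0)=0$ and $\sum g_j=0$, and similarly for $g'$. A small resolution is given by $I=\emptyset$ and $\psi=(g_1,\dots,g_m)$. The classes with $n_\beta\neq0$ are the positive roots of $\mathrm A_{m-1}$. The invariant of the root indexed by $j<k$ is the order of $g_j-g_k$, which is the intersection multiplicity of the two branches. By Theorem~\ref{main}, a contactomorphism induces an isomorphism of the root systems which preserves these numbers. Up to sign, such an isomorphism is a permutation of the indices, and this gives the required bijection.

Conversely, suppose that the branches are numbered so that the intersection multiplicities agree, and consider the functions $(1-s)g_j+sg'_j$. The orders of their differences are constant for $s$ outside a finite subset of $\C\setminus\{0,1\}$. Over the complement of this set, the corresponding threefold singularities have constant Milnor number. Their general sections by linear subspaces of dimensions $3$, $2$ and $1$ have Milnor numbers $m-1$, $1$ and $1$. By \cite{Te}, the family satisfies the Whitney conditions, and so locally in $s$ it has a uniform Milnor radius. Gray stability, applied along a path from $s=0$ to $s=1$, gives a contactomorphism of the links.
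\end{proof}

\begin{rem}
The contact link does not determine the analytic type: when $g$ defines four distinct lines, Corollary~\ref{cA} shows that the link is independent of their cross-ratio. When $g$ has singular branches, we do not know whether the link of $xy=g(z,t)$ determines their Puiseux exponents. The method of this paper gives no information in the extreme case of an irreducible $g$, since then $H^2(L)=0$.
\end{rem}

\noindent Mathematics Subject Classification (2020): 14B05, 14E30, 14N35, 32S25, 53D35, 53D45

\end{document}
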